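\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Qbar{\overline{\Q}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\SL{\operatorname{SL}}
\def\PSL{\operatorname{PSL}}
\def\PGL{\operatorname{PGL}}
\def\tr{\operatorname{tr}}
\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}

\title[Galois orbits of isogeny points via Runge's method]{Galois orbits of isogeny points on curves via Runge's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The main difficulty in the Zilber--Pink conjecture for $Y(1)^n$ is to show that points with isogenous coordinates have many Galois conjugates. Let $C \subset Y(1)^2$ be a non-special curve with a boundary point each of whose coordinates is the cusp or a singular modulus. We prove that a non-CM point of $C$ whose coordinates are linked by a cyclic isogeny of degree $N$ has degree $\gg N^{\delta}$, for an absolute constant $\delta > 0$. One isogeny suffices, and $C$ may be symmetric. The proof applies Runge's method on covers of $C$ whose level depends on the point. We deduce the Zilber--Pink conjecture for a new class of curves in $Y(1)^n$, which includes every curve over $\overline{\mathbb{Q}}$ on which all but one of the coordinates have a common pole.
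\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

If $E_1$ and $E_2$ are isogenous elliptic curves over a number field of degree $d$, then a theorem of Masser and W\"ustholz \cite{MW} provides an isogeny between them whose degree is bounded by a polynomial in $d$ and the height of $E_1$. An upper bound for the height therefore turns into a lower bound for $d$. Lower bounds of this kind are the arithmetic input in the Pila--Zannier strategy for unlikely intersections.

The subject of this article is the Zilber--Pink conjecture for curves in $Y(1)^n$, where $Y(1)$ is the $j$-line. The \emph{special subvarieties} of $Y(1)^n$ are the irreducible components of the sets defined by modular relations $\Phi_N(x_i,x_k) = 0$ and by setting coordinates equal to singular moduli. The conjecture predicts that a curve lying in no proper special subvariety meets the union of the special subvarieties of codimension at least $2$ in a finite set. Papas \cite{Papas26} has recently proved this for $n = 3$. For curves over $\Qbar$ and $n \geq 4$, the points that remain to be treated are those at which two \emph{disjoint} pairs of coordinates are isogenous.

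Our approach is to bound the height of such a point using only one of its two isogenies. Write $Y_0(N) \subset Y(1)^2$ for the curve $\Phi_N = 0$. Call a point of $\P^1$ \emph{special} if it is $\infty$ or a singular modulus. A \emph{special boundary point} of a curve $C \subset Y(1)^2$ is a point $(\infty,z)$ or $(z,\infty)$ of its closure in $\P^1 \times \P^1$ with $z$ special. We write $h$ for the absolute logarithmic Weil height. We prove the following.

\begin{theorem}
\label{theorem:main}
There are absolute constants $\kappa, \eta > 0$ with the following property. Let $C \subset Y(1)^2$ be an irreducible curve over $\Qbar$ on which neither coordinate is constant and which is not one of the curves $Y_0(N)$. Suppose that $C$ has a special boundary point. Then every non-CM point $P \in C \cap Y_0(N)$ satisfies
\[
h(P) \ll_C [\Q(P):\Q]^{\kappa} \quad \text{and} \quad N \ll_C [\Q(P):\Q]^{\kappa}.
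\]
If the closure of $C$ contains $(\infty,\infty)$, then also $h(P) \ll_C N^{1/2-\eta}$.
\end{theorem}

For a curve $C \subset Y(1)^n$, we say that a pair of distinct indices $\{i,k\}$ is \emph{admissible} if one of $x_i$ and $x_k$ is constant on $C$, or these two functions have different degrees on $C$, or the image of $C$ under $(x_i,x_k)$ has a special boundary point.

\begin{theorem}
\label{theorem:ZP}
Let $n \geq 3$ and let $C \subset Y(1)^n$ be an irreducible curve over $\Qbar$ that lies in no proper special subvariety. Suppose that of any two disjoint pairs of indices, at least one is admissible. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.

In particular, this holds if the closure of $C$ in $(\P^1)^n$ contains a point at which $n-2$ coordinates are $\infty$ and one further coordinate is special.
\end{theorem}

\begin{remark}
A single modular relation is not an unlikely condition on a curve, and Theorem~\ref{theorem:main} is not a finiteness statement. It says that $C \cap Y_0(N)$ contains no small Galois orbit of non-CM points. The finiteness of the set of such points of bounded degree follows from a theorem of Cadoret and Tamagawa \cite{CT}, which gives no rate of growth.
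\end{remark}

\begin{remark}
Habegger \cite{Hab10} conjectured, for prime $N$, that $h(P) \ll_C \log N$, and he proved this when the two coordinates have different degrees on $C$. When the degrees are equal, eliminating a variable gives $h(P) \leq N^{1+o(1)}$. The last assertion of Theorem~\ref{theorem:main} improves on this, but it does not reach the conjectured bound.
\end{remark}

\begin{remark}
We do not prove the Zilber--Pink conjecture for all curves in $Y(1)^n$. The curves that our method misses are described in Section~\ref{section:remaining}.
\end{remark}

Habegger and Pila \cite{HP} proved the conjecture for asymmetric curves, a condition on the degrees of the coordinates. The results for other curves rest on the $G$-function method of Andr\'e \cite{Andre} and Bombieri. Daw and Orr \cite{DO} treated curves whose closure contains $(\infty,\ldots,\infty)$. Papas \cite{Papas24} studied boundary points all of whose coordinates are special, and Daw, Orr and Papas \cite{DOP} treated curves in $Y(1)^3$ that meet a modular curve in the boundary. These arguments, and that of \cite{Papas26}, use both isogenies. In \cite{DO}, for instance, one isogeny gives an archimedean period relation involving $2\pi i$, and the second serves to eliminate this constant. In Theorem~\ref{theorem:ZP} one coordinate of the boundary point may be arbitrary, and different pairs may use different boundary points. A polynomial bound for isogenies of prime degree over all number fields has been announced by Alp\"oge, with proofs not yet released (see \cite[Section 1.4]{Turcas}). We make no use of it.

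We use no $G$-functions. The principle behind Runge's method, in the form given by Bombieri \cite{Bombieri}, is that a point of large height on a curve must be close to any given point at some place. Levin \cite{Levin} combined this method with coverings, and Bilu and Parent \cite{BP} combined it with modular units and isogeny estimates. In our setting, the isogeny lifts $P$ to a cover of $C$ of each prime level $\ell \nmid N$, as in \cite{CT}. The boundary points that the lifts approach at an archimedean place are determined by whether $\ell$ divides a certain integer, and this integer does not depend on $\ell$. We choose $\ell$ prime to all of these integers that are nonzero. The lifts are then badly distributed among the boundary points, and so $P$ has small height.

Section~\ref{section:back} collects the background we need. In Section~\ref{section:method} we prove the first assertion of Theorem~\ref{theorem:main}, and in Section~\ref{section:ex} we follow the argument for a curve of genus $1$ in $Y(1)^4$. Section~\ref{section:degreefree} gives the last assertion of Theorem~\ref{theorem:main}. We prove Theorem~\ref{theorem:ZP} in Section~\ref{section:remaining}.

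\section{Background}
\label{section:back}

Let $L$ be a number field containing the numbers under discussion. By a \emph{place} $v$ we mean a place $p$ of $\Q$ together with an embedding $\sigma \colon L \to \C_p$, where $\C_\infty = \C$, and we put $|x|_v = |\sigma x|_p$. The symbol $\sum_v$ denotes the sum over all places, divided by $[L:\Q]$. It is unchanged when $L$ is enlarged. Thus
\[
h(\alpha_1,\ldots,\alpha_n) = \sum_v \max_i \log^+ |\alpha_i|_v .
\]
We measure the common denominator of $\alpha$ and $\beta$ by
\[
g(\alpha,\beta) = \sum_v \min(\log^+|\alpha|_v, \log^+|\beta|_v) = h(\alpha) + h(\beta) - h(\alpha,\beta).
\]

The \emph{size} of a nonzero polynomial over $\Qbar$ is the maximum of $2$, its degree, and the projective height of its coefficients. For polynomials of size at most $B$ in a bounded number of variables, factors and nonzero resultants have size $B^{O(1)}$. In one variable, the roots have height $O(B)$. See \cite[Chapter 1]{BG} for these estimates. It follows that if $f_1, f_2, f_3$ are nonconstant functions on a curve, and $(f_1,f_2)$ and $(f_2,f_3)$ satisfy polynomial relations of size at most $B$, then $(f_1,f_3)$ satisfies one of size $B^{O(1)}$. Indeed, we may take the two relations to be irreducible, and their resultant in the middle variable is then nonzero.

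We use Runge's method through the next proposition, in which $(a)_\infty$ denotes the polar divisor of a function $a$. It is a weak form of theorems of Abouzaid \cite{Abouzaid} and Bartolom\'e \cite{Bartolome}. The polynomial dependence on $B$ is essential for us, so we include a proof, along the lines of Habegger's \cite{Hab17}.

\begin{proposition}
\label{prop:runge}
There is an absolute constant $c_1$ with the following property. Let $a$ and $b$ be nonconstant functions on a smooth projective irreducible curve $Z/\Qbar$ that satisfy a polynomial relation of size at most $B$. Let $r$ be the degree of $\inf((a)_\infty,(b)_\infty)$. If $\alpha, \beta \in \Qbar$ are the values of $a$ and $b$ at a point of $Z$, then for every integer $k \geq 1$,
\[
\left| g(\alpha,\beta) - \frac{r}{\deg a}\, h(\alpha) \right| \leq \frac{h(\alpha)}{k} + (kB)^{c_1}.
\]
\end{proposition}

\begin{proof}
The ratio $r/\deg a$ is unchanged if we replace $Z$ by the curve with function field $\Qbar(a,b)$. After replacing $B$ by a fixed power, we may also assume that the relation $F(X,Y)$ is irreducible. Put $n = \deg a = \deg_Y F$ and $m = \deg b = \deg_X F$. Put $\delta = n+m-r$ and $H = h(\alpha,\beta)$. Since $\beta$ is a root of the nonzero polynomial $F(\alpha,Y)$,
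\begin{equation}
\label{E:crude}
H \leq B^{O(1)}(h(\alpha)+1).
\end{equation}
Let $K \geq 1$ be an integer. We write $\mathcal{R}$ for any quantity of absolute value at most $B^{O(1)}H/K + (KB)^{O(1)}$.

Let $(f_i)$ be either $(1,a,b)$ or $(1,b)$, with $f_0 = 1$, and let $D$ be the supremum of the polar divisors of the $f_i$. Thus $\deg D$ is $\delta$ or $m$. Put $T = \lceil K \deg D/n \rceil + 4m$, and let $V$ be the span of the monomials $a^s b^t$ with $0 \leq s \leq T$ and $0 \leq t < n$. Then $\dim V = n(T+1)$, so $V$ has codimension at most $nm$ in the Riemann--Roch space $\mathcal{L}(T(a)_\infty + n(b)_\infty)$. The genus of $Z$ is at most $nm$, and hence
\[
\dim \mathcal{L}(T(a)_\infty - KD) \geq 3nm+1.
\]
The latter space therefore contains a function $f \neq 0$ with $f f_i^K \in V$ for every $i$.

In other words, there are polynomials $A_i$, of degree at most $T$ in $X$ and less than $n$ in $Y$, and polynomials $Q_i$ such that
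\[
A_0 \neq 0 \quad \text{and} \quad A_0 f_i^K - A_i = F Q_i .
\]
Here we read $a$ and $b$ as $X$ and $Y$. These identities form a linear system in $(KB)^{O(1)}$ unknowns. Its coefficients are $0$, $\pm 1$ and, up to sign, coefficients of $F$, one of which we may take to be $1$. By Cramer's rule, its solution space has a basis of vectors of projective height $(KB)^{O(1)}$. We use a basis vector with $A_0 \neq 0$.

If $A_0(\alpha,\beta) \neq 0$, then the projective points $(f_i(\alpha,\beta)^K)_i$ and $(A_i(\alpha,\beta))_i$ are equal, and their height is at most $T h(\alpha) + n h(\beta) + (KB)^{O(1)}$. Dividing by $K$, the two choices of $(f_i)$ give
\begin{equation}
\label{E:upper}
H \leq \frac{\delta}{n}\, h(\alpha) + \mathcal{R} \quad \text{and} \quad h(\beta) \leq \frac{m}{n}\, h(\alpha) + \mathcal{R}.
\end{equation}
If $A_0(\alpha,\beta) = 0$, then $\alpha$ is a root of the resultant of the coprime polynomials $A_0$ and $F$. In this case $H \leq (KB)^{O(1)}$ by \eqref{E:crude}, so \eqref{E:upper} still holds.

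Exchanging $a$ and $b$ shows that $h(\beta) = (m/n)h(\alpha) + \mathcal{R}$. Next, at each common pole of $a$ and $b$ there is at most one $t$ for which the leading terms of $a$ and $tb$ cancel. Hence $a+tb$ has degree $\delta$ for some integer $1 \leq t \leq B+1$. The second inequality in \eqref{E:upper}, applied to the pair $(a+tb,a)$, gives
\[
h(\alpha) \leq \frac{n}{\delta}\, h(\alpha+t\beta) + \mathcal{R} \leq \frac{n}{\delta}\, H + \mathcal{R}.
\]
Thus $H = (\delta/n)h(\alpha) + \mathcal{R}$, and so $g(\alpha,\beta) = (r/n)h(\alpha) + \mathcal{R}$. By \eqref{E:crude}, it now suffices to take $K = k\lceil B\rceil^{c}$ for a large absolute integer $c$.
\end{proof}

If $x_1$ is not a singular modulus and $\Phi_N(x_1,x_2) = 0$, then the homomorphisms between the corresponding elliptic curves are the multiples of one isogeny of degree $N$. The isogeny estimate therefore takes the following form.

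\begin{proposition}[{\cite{MW}, \cite[Th\'eor\`eme 1.4]{GR}}]
\label{prop:MW}
Suppose that $x_1, x_2 \in \Qbar$ are not singular moduli and $\Phi_N(x_1,x_2) = 0$. If $d = [\Q(x_1,x_2):\Q]$, then $N \ll d^2 (h(x_1) + \log 2d)^2$, with an absolute implied constant.
\end{proposition}

For Theorem~\ref{theorem:ZP} we rely on the following results.

\begin{proposition}
\label{prop:known}
Let $C \subset Y(1)^n$ be an irreducible curve over $\Qbar$ that lies in no proper special subvariety.
\begin{enumerate}
\item Only finitely many points of $C$ have a singular modulus as a coordinate and lie on a special subvariety of codimension at least $2$.
\item Suppose that $x_i$ and $x_k$ have different degrees on $C$, where a constant has degree $0$. Then $h(P) \ll_C \log 2N$ for all $P \in C$ with $\Phi_N(x_i,x_k) = 0$.
\item Let $\{i,k\} \neq \{i',k'\}$ be pairs of distinct indices. Let $\Sigma$ be the set of $P \in C$ with no singular coordinate at which $\Phi_N(x_i,x_k) = \Phi_{N'}(x_{i'},x_{k'}) = 0$ for some $N, N'$. If there is a $\delta > 0$ such that $[\Q(P):\Q] \gg \max(N,N')^{\delta}$ on $\Sigma$, then $\Sigma$ is finite.
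\item If the two pairs in (3) have an index in common, then $\Sigma$ is finite.
\end{enumerate}
\end{proposition}

\noindent Part (1) is \cite[Theorem 2]{HP}. Part (2) is the height bound of \cite{Hab10}, as used in the proof of \cite[Lemma 4.2]{HP}. Part (3) is the counting argument of \cite[Proposition 5.1]{HP}, which needs asymmetry only to supply the Galois bound; see \cite[Section 1.A]{DO} and \cite[Section 8.3]{Papas26}. Part (4) is \cite[Theorem 1.3 and Remark 8.4]{Papas26}.

\section{Description of the method}
\label{section:method}

Let $C$ be as in Theorem~\ref{theorem:main}. After exchanging the coordinates if necessary, its special boundary point is $(\infty,z)$. Let $S$ be the smooth projective model of $C$, with coordinate functions $j_1$ and $j_2$. From now on, implied constants may depend on $C$, while the exponents $c_2, c_3, \ldots$ are absolute. The letter $\ell$ denotes a prime larger than a constant $\ell_0 \geq 5$ that depends only on $C$, and which we enlarge when needed.

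Fix a non-CM point $P = (x_1,x_2)$ of $C \cap Y_0(N)$, and a point of $S$ above it, also called $P$. Put $d = [\Q(x_1,x_2):\Q]$ and $h = h(x_1)$, so that $h(x_1,x_2) \ll h+1$. Let $E_i/\Qbar$ have $j$-invariant $x_i$, and let $\phi \colon E_1 \to E_2$ be the isogeny of degree $N$, which is unique up to sign. Most of the work goes into proving that
\begin{equation}
\label{E:goal}
h \ll (d \log 2N)^{c_2}.
\end{equation}

\begin{step}
\label{Step1} Estimate a modular unit at every place.
\end{step}

\noindent Let $E$ be an elliptic curve in characteristic $0$, let $G \subset E$ be a subgroup of order $\ell$, and let $\pi \colon E \to E/G$ be the quotient map. For a nonzero invariant differential $\omega$ on $E/G$, put
\[
u(E,G) = \frac{\Delta(E,\pi^*\omega)}{\Delta(E/G,\omega)}.
\]
This does not depend on $\omega$, and it defines a function on $X_0(\ell)$ over $\Q$. For $E = \C/(\Z+\Z\tau)$, the values of $u$ at $G = \langle 1/\ell \rangle$ and at $G = \langle (\tau+s)/\ell \rangle$, $0 \leq s < \ell$, are
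\begin{equation}
\label{E:values}
\frac{\Delta(\tau)}{\ell^{12}\Delta(\ell\tau)} \quad \text{and} \quad \frac{\Delta(\tau)}{\Delta((\tau+s)/\ell)}.
\end{equation}
The same $q$-expansions give the values on a Tate curve, where the first subgroup is $\mu_\ell$. The product $\prod_G (U - u(E,G)^{-1})$ is a polynomial $\Psi_\ell(j(E),U)$ with integer coefficients and constant term $\ell^{12}$; see \cite[Chapter 12, Section 1]{Lang}.

The product expansion of $\Delta$ gives $\log|\Delta(\tau)| = -2\pi \Im\tau + O(1/\Im\tau)$. On the standard fundamental domain we have $\log^+|j(\tau)| = 2\pi\Im\tau + O(1)$, and consequently
\begin{equation}
\label{E:jbound}
\log^+|j(\tau)| \ll \Im\tau + 1/\Im\tau
\end{equation}
on the whole upper half-plane. So when $|j| = 1$, the roots of $\Psi_\ell(j,U)$ and of $\Phi_\ell(j,U)$ have absolute value at most $e^{O(\ell)}$. Both polynomials have degree $O(\ell)$, and Cauchy's estimate shows that both have size $O(\ell^2)$.

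Now let $E$ be defined over $\Qbar$, and put $Y_v = \log^+|j(E)|_v$. If $v$ is archimedean, we write $E$ at $v$ as $\C/(\Z+\Z\tau)$ with $\tau$ in the fundamental domain, and put $G_v = \langle 1/\ell\rangle$. If $v$ is finite and $Y_v > 0$, then $E$ is a Tate curve over $\C_p$, and we put $G_v = \mu_\ell$. We call $G_v$ the \emph{canonical subgroup} at $v$. We claim that
\begin{equation}
\label{E:local}
\log^+|u(E,G)|_v = e_v +
\begin{cases}
(\ell-1)Y_v & \text{if $G$ is canonical at $v$,}\\
0 & \text{otherwise,}
\end{cases}
\end{equation}
where $e_v = O(\ell)$ if $v \mid \infty$, $0 \leq e_v \leq 12\log\ell$ if $v \mid \ell$, and $e_v = 0$ at all other places. When $G_v$ is defined, this follows from \eqref{E:values}. At the remaining places $j(E)$ is integral, so the numbers $u(E,G)^{-1}$ are integral and have product $\ell^{12}$. This proves the claim. Summing over $v$ and $G$ gives
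\begin{equation}
\label{E:heightu}
\sum_G h(u(E_1,G)) = (\ell-1)h + O(\ell^2).
\end{equation}

\begin{step}
\label{Step2} Construct an irreducible cover of level $\ell$.
\end{step}

\noindent Let $S^\circ \subset S$ be the open set on which $j_1, j_2 \notin \{0,1728,\infty\}$. It contains $P$, and it carries elliptic schemes $\mathcal{E}_i$ with $j$-invariants $j_i$. The pairs $(G_1,G_2)$ of subgroups $G_i \subset \mathcal{E}_i$ of order $\ell$ are parametrized by a finite \'etale cover of $S^\circ$ of degree $(\ell+1)^2$. We show by a standard monodromy argument that this cover is connected.

Let $\rho_i \colon \pi_1(S^\circ(\C)) \to \SL_2(\Z)$ be the monodromy of $\mathcal{E}_i$. Since $j_i$ is nonconstant, the image of $\rho_i$ has finite index. We claim that $(\tr\rho_1(\gamma))^2 \neq (\tr\rho_2(\gamma))^2$ for some $\gamma$. If not, the Zariski closure of the image of $(\rho_1,\rho_2)$ in $\PGL_2 \times \PGL_2$ is a proper subgroup, defined over $\Q$, that surjects onto both factors. By Goursat's lemma, it is the graph of conjugation by an element of $\PGL_2(\Q)$. On a cover of $S^\circ$ of degree at most $2$, the rational homology local systems of $\mathcal{E}_1$ and $\mathcal{E}_2$ are then isomorphic and absolutely irreducible, so the flat homomorphisms between them form a line. By the theorem of the fixed part \cite[Section 4.1]{Deligne}, this line is a Hodge substructure in every fiber, and it must have type $(0,0)$. The fibers of $\mathcal{E}_1$ and $\mathcal{E}_2$ are therefore linked by isogenies of a fixed degree. This is impossible because $C$ is not a modular curve, and the claim follows.

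For large $\ell$, each $\rho_i$ surjects onto the simple group $\PSL_2(\F_\ell)$, which has no proper subgroup of index less than $\ell$. The image of $(\rho_1,\rho_2)$ is then either $\PSL_2(\F_\ell)^2$ or the graph of an automorphism. Every automorphism is induced by $\PGL_2(\F_\ell)$ and preserves the square of the trace, so the element $\gamma$ excludes the second case for large $\ell$. Hence the cover is connected.

Let $S_\ell$ be its smooth projective model. This is the normalization of the fiber product of $S$ and $X_0(\ell)^2$ over $\P^1 \times \P^1$. Define a function on $S_\ell$ by
\[
a = u(\mathcal{E}_1,G_1).
\]
By \eqref{E:values}, the poles of $a$ are the points above poles of $j_1$ at which $G_1$ is the subgroup $\mu_\ell$ of the Tate curve. At such a point, the order of $a$ is $\ell-1$ times that of $j_1$. There are $\ell+1$ choices for $G_2$, so
\begin{equation}
\label{E:dega}
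\deg a = (\ell^2-1)\deg j_1,
\end{equation}
where $\deg j_1$ is the degree on $S$.

\begin{step}
\label{Step3} Lift the point using the isogeny.
\end{step}

\noindent If $z$ is a singular modulus, let $\mathcal{O}$ be the corresponding order and $H_{\mathcal{O}} \in \Z[T]$ its class polynomial. Define a second nonconstant function on $S_\ell$ by
\[
b =
\begin{cases}
u(\mathcal{E}_2,G_2) & \text{if } z = \infty,\\
1/H_{\mathcal{O}}(j(\mathcal{E}_2/G_2)) & \text{if } z \neq \infty.
\end{cases}
\]
The functions $a$ and $b$ are joined by a chain of at most four relations, which come from $\Psi_\ell$, $\Phi_\ell$, $H_{\mathcal{O}}$ and the equation of $C$. Hence they satisfy a relation of size at most $\ell^{c_3}$, once $\ell_0$ is large.

Suppose that $\ell \nmid N$. Each subgroup $G \subset E_1$ of order $\ell$ gives a point
\[
P_G = (P,G,\phi(G)) \in S_\ell(\Qbar).
\]
It is not a pole of $a$ or $b$, since $E_2$ does not have CM. Let $r$ be the degree of $\inf((a)_\infty,(b)_\infty)$. We apply Proposition~\ref{prop:runge} at each $P_G$ and add the results. By \eqref{E:heightu} and \eqref{E:dega}, for every integer $k \geq 1$,
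\begin{equation}
\label{E:main}
\sum_G g(a(P_G),b(P_G)) = \frac{r\,h}{(\ell+1)\deg j_1} + O\left(\frac{\ell h}{k} + (k\ell)^{c_4}\right),
\end{equation}
where we may assume that $c_4 \geq 1$. In the next two steps we compute the left side place by place.

\begin{step}
\label{Step4} Bound the height when $z = \infty$.
\end{step}

\noindent Let $r_0 > 0$ be the degree of $\inf((j_1)_\infty,(j_2)_\infty)$ on $S$, and put $\theta = r_0/\deg j_1$. Above each common pole of $j_1$ and $j_2$ there is exactly one common pole of $a$ and $b$, given by $G_1 = \mu_\ell$ and $G_2 = \mu_\ell$. These subgroups are rational over the completed function field, so this point is unramified over $S$. Therefore $r = (\ell-1)r_0$.

Put $m_v = \min(\log^+|x_1|_v,\log^+|x_2|_v)$. Let $W(\ell)$ be the part of $\sum_v m_v$ contributed by the places at which $\phi$ carries the canonical subgroup of $E_1$ to that of $E_2$. By \eqref{E:local}, the left side of \eqref{E:main} equals $(\ell-1)W(\ell) + O(\ell^2)$. Hence, for $\ell \nmid N$,
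\begin{equation}
\label{E:equi}
W(\ell) = \frac{\theta h}{\ell+1} + O\left(\frac{h}{k} + (k\ell)^{c_4}\right).
\end{equation}

We now determine which places contribute to $W(\ell)$. At a finite place with $m_v > 0$, the map $\phi$ is an isogeny of Tate curves. It is induced by a power map on $\mathbb{G}_m$ and has degree prime to $\ell$, so it carries $\mu_\ell$ onto $\mu_\ell$. Such a place contributes for every $\ell \nmid N$.

For each of the $d$ embeddings $\sigma \colon \Q(x_1,x_2) \to \C$, fix $\tau_1$ and $\tau_2$ in the fundamental domain with $j(\tau_i) = \sigma x_i$. We use these at all places above $\sigma$, and write $m_\sigma$ for the common value of $m_v$. The isogeny is multiplication by a number $\lambda = n_\sigma\tau_2 + n'_\sigma$, where the integers $n_\sigma$ and $n'_\sigma$ are determined up to a common sign. Comparing covolumes gives $N \Im\tau_2 = |\lambda|^2 \Im\tau_1$, and so
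\begin{equation}
\label{E:nsigma}
n_\sigma^2\, \Im\tau_1 \Im\tau_2 \leq N.
\end{equation}
The isogeny sends $1/\ell$ to $\lambda/\ell$. Thus $\sigma$ contributes exactly when $\ell \mid n_\sigma$. It follows that
\begin{equation}
\label{E:W}
W(\ell) = W_0 + \frac{1}{d} \sum_{n_\sigma \neq 0,\ \ell \mid n_\sigma} m_\sigma,
\end{equation}
where $W_0$, the contribution of the finite places and of the $\sigma$ with $n_\sigma = 0$, does not depend on $\ell$.

Let $M$ be the product of $N$ and the nonzero integers $|n_\sigma|$. By \eqref{E:nsigma}, we have $\log M \ll d\log 2N$. Chebyshev's estimate gives primes $\ell_0 < \ell_1 < \ell_2 \ll d\log 2N$ that do not divide $M$. Then $W(\ell_1) = W(\ell_2) = W_0$. We take $k = \ell_2^3$ in \eqref{E:equi} for both primes and subtract, to obtain
\[
\frac{\theta h}{(\ell_2+1)^2} \ll \frac{h}{\ell_2^3} + \ell_2^{4c_4}.
\]
For $\ell_0$ large, this gives $h \ll \ell_2^{4c_4+2}$ and proves \eqref{E:goal}.

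\begin{step}
\label{Step5} Bound the height when $z$ is a singular modulus.
\end{step}

\noindent By Step~\ref{Step4}, we may assume that the closure of $C$ does not contain $(\infty,\infty)$. We take $\ell_0$ larger than the absolute value of the discriminant of $\mathcal{O}$, and we use only primes $\ell$ that split in $\mathcal{O}$. Let $\mathfrak{l}$ be a prime of $\mathcal{O}$ above $\ell$, and let $E_z$ have $j$-invariant $z$. Then $E_z/E_z[\mathfrak{l}]$ again has endomorphism ring $\mathcal{O}$. There is a point of $S_\ell$ above $(\infty,z)$ whose images in $X_0(\ell)$ are the cusp $\infty$ and $(E_z,E_z[\mathfrak{l}])$. It is a pole of both $a$ and $b$, so $r \geq 1$. We will choose $\ell$ so that
\begin{equation}
\label{E:small}
\sum_G g(a(P_G),b(P_G)) \ll \ell^4.
\end{equation}

Let $v$ be a finite place. If $|x_1|_v \leq 1$, then $\log^+|a(P_G)|_v$ is the term $e_v$ of \eqref{E:local}. If $|x_1|_v > 1$, then the isogenous curve $E_2/\phi(G)$ also has non-integral $j$-invariant at $v$. Since $H_{\mathcal{O}}$ is monic, $|b(P_G)|_v < 1$. So the finite places contribute $O(\ell\log\ell)$ to \eqref{E:small}. At the archimedean places, the non-canonical subgroups contribute $O(\ell^2)$ by \eqref{E:local}.

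It remains to treat the canonical subgroup at each embedding $\sigma \colon \Q(x_1,x_2) \to \C$. Put $Y_\sigma = \log^+|\sigma x_1|$. Let $F_0(X,Y) \in \Z[X,Y]$ define the union of the Galois conjugates of $C$, and let $f(Y)$ be its leading coefficient in $X$. Our assumption on $(\infty,\infty)$ says that $\deg f = \deg_Y F_0$. When $Y_\sigma$ is large, the equation $F_0(\sigma x_1,\sigma x_2) = 0$ therefore forces $\sigma x_2$ to be bounded and $|f(\sigma x_2)| \ll e^{-Y_\sigma}$. For each root of $f$, fix a preimage under $j$ in the upper half-plane. There are then constants $Y_0, \epsilon > 0$, depending only on $C$, with the following property. If $Y_\sigma \geq Y_0$, then for one of these preimages $\tau_0$ we can choose $\tau_2$ with
\[
j(\tau_2) = \sigma x_2 \quad \text{and} \quad |\tau_2-\tau_0| \leq e^{-\epsilon Y_\sigma} \leq \tfrac14 \Im\tau_0 .
\]
For such a $\sigma$, choose $\tau_1$ in the fundamental domain with $j(\tau_1) = \sigma x_1$. The isogeny is multiplication by $s\tau_2+t$ for some integers $s$ and $t$, not both zero. Since $|s\tau_2+t|^2 = N\Im\tau_2/\Im\tau_1$, we have $|s|,|t| \ll \sqrt{N}$. Put $\Lambda = \Z+\Z\tau_0$ and $\lambda = s\tau_0+t$.

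If $\tau_0$ is quadratic, let $A > 0$ be the leading coefficient of its primitive minimal polynomial over $\Z$. The algebraic integer $\xi = A\tau_0$ preserves $\Lambda$, and we define
\[
n_\sigma = [\Lambda : \Z\lambda + \Z\xi\lambda] = A|\lambda|^2 .
\]
If $\tau_0$ is not quadratic, or if $Y_\sigma < Y_0$, we put $n_\sigma = 1$. In every case $n_\sigma$ is an integer, independent of $\ell$, with $1 \leq n_\sigma \ll N$. By the prime number theorem for arithmetic progressions, there is a prime $\ell$ that splits in $\mathcal{O}$ and satisfies
\[
\ell_0 < \ell \ll d\log 2N \quad \text{and} \quad \ell \nmid N\prod_\sigma n_\sigma .
\]

Fix this $\ell$, and suppose that $Y_\sigma \geq Y_0$. Let $J(\tau)$ be the $j$-invariant of the lattice $\Z+\Z\tau+\Z(s\tau+t)/\ell$. Since $\ell \nmid N$, the integers $s$ and $t$ are not both divisible by $\ell$, so $J(\tau)$ is $j(\ell\tau)$ or $j((\tau+i)/\ell)$ for an integer $i$. For the canonical subgroup $G$, the value of $b(P_G)$ at a place above $\sigma$ is $1/H_{\mathcal{O}}(J(\tau_2))$.

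We claim that $H_{\mathcal{O}}(J(\tau_0)) \neq 0$. Otherwise the lattice $\Lambda' = \Lambda+\Z\lambda/\ell$ has multiplier ring $\mathcal{O}$, and in particular $\tau_0$ is quadratic. From $\ell\Lambda' \subset \Lambda \subset \Lambda'$ we get $\ell\xi \in \mathcal{O}$. The conductor of $\mathcal{O}$ is prime to $\ell$, so $\xi \in \mathcal{O}$. Then both $\lambda$ and $\xi\lambda$ lie in $\ell\Lambda'$, which has index $\ell$ in $\Lambda$. This contradicts $\ell \nmid n_\sigma$, and the claim is proved.

The number $J(\tau_0)$ is a root of $\Phi_\ell(j(\tau_0),U)$, so it has degree $O(\ell)$ and height $O(\ell^2)$. Liouville's inequality gives
\[
|H_{\mathcal{O}}(J(\tau_0))| \geq e^{-O(\ell^3)}.
\]
By \eqref{E:jbound}, the function $H_{\mathcal{O}} \circ J$ is bounded by $e^{O(\ell)}$ on the disc $|\tau-\tau_0| \leq \frac12\Im\tau_0$. Its values at $\tau_2$ and $\tau_0$ therefore differ by at most $e^{O(\ell)-\epsilon Y_\sigma}$. So if $Y_\sigma$ exceeds a suitable constant multiple of $\ell^3$, then $\log^+|b(P_G)|_v \ll \ell^3$ for $v$ above $\sigma$. For all other $\sigma$, including those with $Y_\sigma < Y_0$, we have $\log^+|a(P_G)|_v \ll \ell^4$ by \eqref{E:local}. This proves \eqref{E:small}.

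Finally, we take $k = \ell^3$ in \eqref{E:main}. Since $r \geq 1$, we find that $h/\ell \ll h/\ell^2 + \ell^{4c_4}$. For $\ell_0$ large, this gives $h \ll \ell^{4c_4+1}$, and \eqref{E:goal} follows.

\begin{step}
\label{Step6} Apply the isogeny estimate.
\end{step}

\noindent By Proposition~\ref{prop:MW}, we have $\log 2N \ll \log 2d + \log(h+2)$. Substituting this into \eqref{E:goal} gives $h \ll d^{2c_2}(h+2)^{1/2}$, and hence $h \ll d^{4c_2}$. A second use of Proposition~\ref{prop:MW} gives $N \ll d^{8c_2+2}$. This proves the first assertion of Theorem~\ref{theorem:main}.

\section{Illustrative example}
\label{section:ex}

Let $S$ be the smooth projective curve of genus $1$ given by
\[
w^2 = t^4+2t^3+2t+1,
\]
and let $C \subset Y(1)^4$ be the curve parametrized by
\[
x_1 = t^2+w-1, \quad x_2 = t^2-w-1, \quad x_3 = \frac{1+w}{t^2}-1, \quad x_4 = \frac{1-w}{t^2}-1.
\]
The involutions $(t,w) \mapsto (t,-w)$ and $(t,w) \mapsto (1/t,w/t^2)$ generate a Klein four-group that permutes the coordinates simply transitively. Each of the six plane projections of $C$ is therefore symmetric.

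At the two points with $t = \infty$ we have $w = \pm(t^2+t+O(1))$. The poles of $(x_1,x_2)$ at these points have orders $(2,1)$ and $(1,2)$, so every coordinate has degree $3$. The boundary points of $C$ are
\[
(\infty,\infty,0,-2), \quad (\infty,\infty,-2,0), \quad (0,-2,\infty,\infty), \quad (-2,0,\infty,\infty).
\]
Since $-2$ is not a singular modulus, each of them has a coordinate that is not special. Thus $C$ is not asymmetric in the sense of \cite{HP}, and it has no boundary point of the kind used in \cite{DO} or \cite{Papas24}.

We check that $C$ lies in no proper special subvariety. Two functions that satisfy a modular relation have the same poles, so by symmetry it is enough to consider $x_1$ and $x_2$. These determine $t^2$ and $w$, and then $t = (w^2-t^4-1)/(2t^2+2)$. The image of $(x_1,x_2)$ is therefore a curve of genus $1$ and bidegree $(3,3)$. The only curve $Y_0(N)$ of this bidegree is $Y_0(2)$, which has genus $0$.

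For the pair $\{1,2\}$ we are in the setting of Step~\ref{Step4}, with $r_0 = 2$ and $\theta = 2/3$. At an isogeny point of large height $h$, equation \eqref{E:equi} says that the places where the isogeny preserves the canonical subgroup of order $\ell$ carry a weight close to $2h/(3\ell+3)$. On the other hand, \eqref{E:W} says that this weight is the same for all primes $\ell \nmid M$. The two statements are compatible only if $h$ is bounded by a power of $d\log 2N$.

For the pair $\{1,3\}$ we are in the setting of Step~\ref{Step5}, with $z = 0$ and $H_{\mathcal{O}}(T) = T$. At an embedding where $x_1$ is large, $x_3$ is close to $-2$ or to $0$. In the first case $n_\sigma = 1$. In the second we may take $\tau_0 = e^{2\pi i/3}$, and $n_\sigma$ is the norm of the Eisenstein integer $\lambda$. The height is bounded by a power of the least prime $\ell > \ell_0$ with $\ell \equiv 1 \pmod 3$ that divides neither $N$ nor any of these norms.

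The other four pairs behave like one of these two. By Theorem~\ref{theorem:ZP}, the Zilber--Pink conjecture holds for $C$.

\section{A bound independent of the degree}
\label{section:degreefree}

We now prove the last assertion of Theorem~\ref{theorem:main}, keeping the notation of Step~\ref{Step4}. Instead of avoiding the prime factors of the integers $n_\sigma$, we sum \eqref{E:equi} over $\ell$. This shows that the $n_\sigma$ are often large, and then \eqref{E:nsigma} limits the weights $m_\sigma$.

Put $X = h^{1/(20c_4)}$. We may assume that $X$ is large in terms of $C$ and that $X \geq (\log 3N)^4$, since otherwise the bound is clear. Taking $k = \lceil X^4 \rceil$ in \eqref{E:equi}, we get
\[
W(\ell) = \frac{\theta h}{\ell+1} + O(hX^{-4}) \quad \text{for } \ell_0 < \ell \leq X^2, \ \ell \nmid N.
\]
The product of the primes in $(X^2/2,X^2]$ exceeds $N$, so one of them does not divide $N$. Using this prime in \eqref{E:W} gives $W_0 \ll hX^{-2}$. We also have
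\[
\sum_{\ell \mid N} \frac{\log\ell}{\ell+1} \leq \log\log 3N + O(1) \leq \tfrac14\log X + O(1).
\]
By \eqref{E:W} and Mertens's estimate, it follows that
\begin{equation}
\label{E:logsum}
\frac{1}{d}\sum_{n_\sigma \neq 0} m_\sigma \log|n_\sigma| \geq \sum_{\ell_0 < \ell \leq X,\ \ell \nmid N} (W(\ell)-W_0)\log\ell \geq \tfrac23\,\theta h\log X.
\end{equation}

Proposition~\ref{prop:runge}, applied to $j_1$ and $j_2$ on $S$, shows that $\sum_v m_v \leq \frac43\theta h$ for large $h$. The terms with $|n_\sigma| \leq X^{1/4}$ therefore contribute at most $\frac13\theta h\log X$ to the left side of \eqref{E:logsum}. For each of the other terms, \eqref{E:nsigma} gives
\[
m_\sigma\log|n_\sigma| \ll \min(\Im\tau_1,\Im\tau_2)\log|n_\sigma| \leq \frac{\sqrt{N}\log|n_\sigma|}{|n_\sigma|} \ll \frac{\sqrt{N}\log X}{X^{1/4}}.
\]
There are at most $d$ such terms, so $h \ll \sqrt{N}X^{-1/4}$. That is, $h^{1+1/(80c_4)} \ll \sqrt{N}$. This completes the proof of Theorem~\ref{theorem:main}.

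\section{The remaining cases}
\label{section:remaining}

We now deduce Theorem~\ref{theorem:ZP}. By Proposition~\ref{prop:known}(1), we need only consider points with no singular coordinate. Such a point on a special subvariety of codimension at least $2$ lies in one of the finitely many sets $\Sigma$ of Proposition~\ref{prop:known}(3). By part (4) of that proposition, we may assume that the two pairs are disjoint. One of them, say $\{i,k\}$, is then admissible.

Let $P \in \Sigma$ and put $d = [\Q(P):\Q]$. The coordinates $x_i$ and $x_k$ are not both constant, since otherwise $C$ would lie in a proper special subvariety. If their degrees differ, then Propositions~\ref{prop:known}(2) and~\ref{prop:MW} give $h(P) \ll \log 2d$. If their degrees are equal, then the image of $C$ under $(x_i,x_k)$ satisfies the hypotheses of Theorem~\ref{theorem:main}, and so $h(P) \ll h(x_i(P))+1 \ll d^{\kappa}$. In either case, Proposition~\ref{prop:MW} applied to both pairs gives
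\[
\max(N,N') \ll d^{2\kappa+2}.
\]
Hence $\Sigma$ is finite by Proposition~\ref{prop:known}(3).

For the last assertion of Theorem~\ref{theorem:ZP}, the given boundary point has one unrestricted coordinate. Every pair that omits its index is admissible, and of two disjoint pairs at least one omits it. This completes the proof.

The case left open is that of a curve with two disjoint pairs of indices, neither of which is admissible. For each of these pairs, the two coordinates have the same degree, and at every pole of one of them the other takes a finite value $z$ that is not a singular modulus. Step~\ref{Step5} relies on a proper Galois-stable set of subgroups of order $\ell$ in $E_z$, namely the two that are preserved by $\mathcal{O}$. When $E_z$ does not have CM, Serre's open image theorem \cite{Serre} shows that the Galois action on these subgroups is transitive for large $\ell$. Our argument gives no bound in that situation.

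\begin{thebibliography}{99}

\bibitem{Abouzaid} M. Abouzaid, \emph{Heights and logarithmic gcd on algebraic curves}, Int. J. Number Theory \textbf{4} (2008), 177--197.

\bibitem{Andre} Y. Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{Bartolome} B. Bartolom\'e, \emph{The Skolem--Abouza\"{\i}d theorem in the singular case}, Rend. Lincei Mat. Appl. \textbf{26} (2015), 263--289.

\bibitem{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. (2) \textbf{173} (2011), 569--584.

\bibitem{Bombieri} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013), 2301--2344.

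\bibitem{DO} C. Daw and M. Orr, \emph{Zilber--Pink in a product of modular curves assuming multiplicative degeneration}, Duke Math. J. \textbf{174} (2025).

\bibitem{DOP} C. Daw, M. Orr, and G. Papas, \emph{Some new cases of Zilber--Pink in $Y(1)^3$}, preprint, 2025.

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{40} (1971), 5--57.

\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014), 343--403.

\bibitem{Hab10} P. Habegger, \emph{Weakly bounded height on modular curves}, Acta Math. Vietnam. \textbf{35} (2010), 43--69.

\bibitem{Hab17} P. Habegger, \emph{Quasi-equivalence of heights and Runge's theorem}, in Number theory: Diophantine problems, uniform distribution and applications, Springer, 2017.

\bibitem{HP} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. \textbf{148} (2012), 1--27.

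\bibitem{Lang} S. Lang, \emph{Elliptic functions}, 2nd ed., Graduate Texts in Mathematics 112, Springer, 1987.

\bibitem{Levin} A. Levin, \emph{Variations on a theme of Runge: effective determination of integral points on certain varieties}, J. Th\'eor. Nombres Bordeaux \textbf{20} (2008), 385--417.

\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Estimating isogenies on elliptic curves}, Invent. Math. \textbf{100} (1990), 1--24.

\bibitem{Papas24} G. Papas, \emph{Zilber--Pink in $Y(1)^n$: beyond multiplicative degeneration}, preprint, 2024.

\bibitem{Papas26} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem{Serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{Turcas} G. C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

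\end{thebibliography}

\end{document}
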